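\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\trn}[1]{\lVert#1\rVert_{\mathrm{tr}}}
\newcommand{\hs}[1]{\lVert#1\rVert_{\mathrm{HS}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wh}{\widehat}
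\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{P\'olya's conjecture for high powers of the Laplacian\\
on arbitrary open sets via operator envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda_k^{(s)}$ denote the Dirichlet eigenvalues of $(-\Delta)^s$ on an
open set $\Omega\subset\R^n$ of finite measure. The generalized P\'olya
conjecture asserts that none of them lies below the Weyl term. The
Berezin--Li--Yau method gives this up to the factor $n/(n+2s)$. We prove the
conjecture, with the sharp factor one, in every dimension and for all orders
above an explicit threshold. If $n=2$ and $s\geq5$, or if $n\geq3$ and
$s\geq15n$, then
\[
 \lambda_k^{(s)}\geq(2\pi)^{2s}
 \left(\frac{k+\delta_nk^{1-1/n}}{\omega_n|\Omega|}\right)^{2s/n}
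 \qquad\text{for every }k\geq1,
\]
where $\delta_n>0$ depends only on $n$. Nothing is assumed about the shape,
topology or boundary of $\Omega$. The proof replaces the scalar cap on the
Fourier density by a trace-class operator on each cross-section of $\Omega$,
and counts eigenvalues by the phases of the unitary evolution that these
operators generate. The orders $s=1$ and $s=2$ are not reached.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

Throughout, $n\geq2$ and $\Omega\subset\R^n$ is open, with measure
$V=|\Omega|\in(0,\infty)$. We denote the volume of the unit ball by $\omega_n$
and put
\[
 C_n=(2\pi)^2\omega_n^{-2/n}.
\]
For $s>0$, the closure of the form $\norm{(-\Delta)^{s/2}u}^2_{L^2(\R^n)}$ on
$C_c^\infty(\Omega)$ defines an operator with discrete spectrum
\[
 0<\lambda_1^{(s)}\leq\lambda_2^{(s)}\leq\cdots.
\]
It is the Dirichlet Laplacian for $s=1$, the polyharmonic operator with clamped
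boundary conditions for integer $s$, and the restricted fractional Laplacian
otherwise. By Weyl's law, $\lambda_k^{(s)}\sim C_n^s(k/V)^{2s/n}$ as
$k\to\infty$. P\'olya~\cite{Polya1961} conjectured for $s=1$ that
\begin{equation}\label{eq:polya}
 \lambda_k^{(s)}\geq C_n^sV^{-2s/n}k^{2s/n}\qquad\text{for all }k\geq1.
\end{equation}
The same statement for higher orders is known as the generalized P\'olya
conjecture; see \cite{KuKuTang1992,JiXu2025,JiLuo2026}. The method of
Berezin~\cite{Berezin1972} and Li and Yau~\cite{LiYau1983}, extended to other
orders by Levine and Protter~\cite{LevineProtter1985} and
Laptev~\cite{Laptev1997}, gives
\begin{equation}\label{eq:li-yau}
 \lambda_k^{(s)}\geq\frac{n}{n+2s}\,C_n^sV^{-2s/n}k^{2s/n}.
\end{equation}

For $s=1$, Wang and Xie~\cite{WangXie1,WangXie2} recently raised the
coefficient in \eqref{eq:li-yau} by finding further constraints on the Fourier
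density of the eigenfunctions. Their coefficients stay below one, and
\cite{WangXie1} ends by pointing out that a stronger restriction at the
principal scale is needed to reach it. Our main result reaches the coefficient
one for all sufficiently high orders. Put
\begin{equation}\label{eq:threshold}
 m_2=5,\qquad m_n=15n\quad(n\geq3).
\end{equation}
We prove that there is $\delta_n>0$ such that
\begin{equation}\label{eq:main}
 \lambda_k^{(s)}\geq C_n^sV^{-2s/n}\bigl(k+\delta_nk^{1-1/n}\bigr)^{2s/n}
\end{equation}
for every real $s\geq m_n$, every $\Omega$ and every $k\geq1$. In particular
\eqref{eq:polya} holds strictly, and Weyl's law shows that the leading
coefficient is optimal. In the plane, the generalized P\'olya conjecture is
thereby reduced to the four integer orders $s=1,2,3,4$.

The proof does not pass through eigenvalue sums, which is where the factor in
\eqref{eq:li-yau} is lost. We single out a coordinate $t$ and attach a
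nonnegative trace-class operator $X(t)$ to each cross-section $\Omega_t$. This
operator bounds both the kinetic and the potential part of the energy, and the
number of eigenvalues below a given level is at most $\pi^{-1}\int\tr X(t)\dd t$.
The trace of $X(t)$ is the Weyl density times the integral of a cutoff function
for $\Omega_t$, plus a boundary cost. The cost does not grow with $s$. On the
other hand, test functions vanish to high order at the boundary, so Taylor's
formula lets us move the cutoff into the section. For $s\geq m_n$ the volume
saved exceeds the cost, whatever the geometry of the section.

To our knowledge, \eqref{eq:polya} was not previously known for arbitrary open
sets for any order $s$ in any dimension $n\geq2$. The known cases restrict the
geometry. For $s=1$, and hence for $s\geq1$ by \eqref{eq:monotone} below, they
include tiling domains~\cite{Polya1961}, certain products
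\cite{Laptev1997,HeWang2026}, balls~\cite{FLPS2023} and, by a recent theorem of
Tang and Wang~\cite{TangWang2026}, bounded simply connected planar domains.
Jiang and Lin~\cite{JiangLin2026} obtained the inequality up to an
$\varepsilon$-loss above an explicit energy on Lipschitz domains. Some
restriction on the order is necessary, since \eqref{eq:polya} fails in the
plane for $s<0.492$ \cite{KLS2019}. Our theorem does not settle P\'olya's
original case $s=1$, or the clamped plate $s=2$.

Two ideas in the proof come from earlier work. Treating all variables but one
as an operator coefficient is the lifting idea of Laptev and
Weidl~\cite{LaptevWeidl2000}. Counting eigenvalues through the monotone phases
of a unitary family is classical for canonical systems~\cite{GohbergKrein1970}.
It is also the last step in \cite{TangWang2026}, where the unitary transport
runs along the boundary curve. Here it runs across the sections, and no
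topological hypothesis arises.

Section~\ref{sec:preliminaries} fixes the notation and proves the counting
principle. Section~\ref{sec:envelope} constructs the operator envelope and
estimates its boundary cost. Section~\ref{sec:main-results} chooses the cutoffs
and proves \eqref{eq:main}, first for $n\geq3$ and then for $n=2$.
Section~\ref{sec:conclusions} discusses the remaining orders.

\section{Preliminaries}\label{sec:preliminaries}

Hilbert spaces are complex, and inner products are linear in the first
argument. The trace and Hilbert--Schmidt norms are written $\trn{\cdot}$ and
$\hs{\cdot}$. By the min--max principle,
\begin{equation}\label{eq:minmax}
 \lambda_k^{(s)}=\inf_{\substack{\cV\subset C_c^\infty(\Omega)\\ \dim\cV=k}}\
 \max_{\substack{u\in\cV\\ \norm u=1}}\norm{(-\Delta)^{s/2}u}^2 .
\end{equation}
H\"older's inequality in Fourier space therefore gives
\begin{equation}\label{eq:monotone}
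 \bigl(\lambda_k^{(s)}\bigr)^{1/s}\geq\bigl(\lambda_k^{(m)}\bigr)^{1/m}
 \qquad(s\geq m>0),
\end{equation}
so it suffices to prove \eqref{eq:main} for the integer $s=m_n$.

Put $d=n-1$ and write points of $\R^n$ as $(x,t)\in\R^d\times\R$. A hat denotes
the unitary Fourier transform in $x$, and $D=-\ii\nabla_x$. On the open unit
ball $B\subset\R^d$ define
\[
 \kappa(\xi)=(1-|\xi|^2)^{1/2},\qquad
 M_\alpha=(2\pi)^{-d}\int_B\kappa^\alpha\dd\xi,\qquad
 \mathrm d\sigma=(2\pi)^{-d}\frac{\mathrm d\xi}{\kappa}.
\]
Under the probability measure $\sigma/M_{-1}$, the point $(\xi,\kappa(\xi))$ is
uniformly distributed on a hemisphere of $\mathbb S^{n-1}$, so the mean of
$\kappa^2$ is $1/n$. Also $2\int_B\kappa=\omega_n$. Hence
\begin{equation}\label{eq:moments}
 M_{-1}=nM_1,\qquad \frac{M_1}{\pi}=\frac{\omega_n}{(2\pi)^n}=C_n^{-n/2}.
\end{equation}
Let $\cH=L^2(B,\mathrm d\xi)$. For $\alpha\geq-1/2$ and $a\in\cH$ set
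\[
 (E_\alpha a)(x)=(2\pi)^{-d/2}\int_B\kappa(\xi)^\alpha a(\xi)e^{\ii x\cdot\xi}\dd\xi .
\]
For each $x$, the functional $a\mapsto(E_\alpha a)(x)$ has norm
$M_{2\alpha}^{1/2}$. Thus, for multiplication by $\zeta\in L^2(\R^d)$,
\begin{equation}\label{eq:hs}
 \hs{\zeta E_\alpha}^2=M_{2\alpha}\norm{\zeta}_{L^2}^2 .
\end{equation}
If $\alpha\geq0$, then $E_\alpha$ is also a contraction from $\cH$ to
$L^2(\R^d)$.

The next lemma takes the place that the bathtub principle has in the Li--Yau
argument. It turns an operator bound into an eigenvalue count with no loss in
the constant.

\begin{lemma}[Counting principle]\label{lem:count}
Let $X(t)$, $t\in I=[t_0,t_1]$, be a piecewise constant family of nonnegative
trace-class operators on $\cH$. Let $\cV$ be a normed space of dimension $k$,
and let $u\mapsto a_u$ be a linear map from $\cV$ to $C^1(I;\cH)$ with
$a_u(t_0)=a_u(t_1)=0$. Suppose that, for some $\delta>0$,
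\begin{equation}\label{eq:count-hyp}
 \int_I\bigl(2\re\ip{a_u'}{b}-\ip{Xb}{b}-\ip{Xa_u}{a_u}\bigr)\dd t
 \leq-\delta\norm u^2
\end{equation}
for all $u\in\cV$ and all piecewise continuous $b:I\to\cH$. Then
\[
 k\leq\frac1\pi\int_I\tr X(t)\dd t .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to matrices.}
Since $\cV$ has finite dimension, there is an orthogonal projection $P$ of
finite rank such that
\[
 \int_I\ip{Xa_u}{a_u}\dd t\leq\int_I\ip{XPa_u}{Pa_u}\dd t+\frac\delta2\norm u^2
 \qquad(u\in\cV).
\]
Fix $\varepsilon>0$ and let $Y=PXP+\varepsilon P$, acting on the range of $P$.
Put $z=Pa_u$ and take $b=Y^{-1}z'$ in \eqref{eq:count-hyp}. Since
$\ip{Xb}{b}\leq\ip{Yb}{b}$, we obtain
\begin{equation}\label{eq:matrix}
 \int_I\ip{Y^{-1}z'}{z'}\dd t<\int_I\ip{Yz}{z}\dd t\qquad(u\neq0).
\end{equation}
In particular these functions $z$ form a space of dimension $k$.

\medskip\noindent\emph{Step 2: a first-order system.}
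For $\theta\in[0,2\pi)$, consider $-\ii Y^{-1}\frac{\mathrm d}{\mathrm dt}$ on
$H^1$ functions with $z(t_1)=e^{\ii\theta}z(t_0)$. It is self-adjoint for the
inner product $\int_I\ip{Yz_1}{z_2}\dd t$ and has compact resolvent. The
functions from Step~1 vanish at both ends, so they lie in its domain for every
$\theta$. By \eqref{eq:matrix} and the spectral theorem, it has at least $k$
eigenvalues in $(-1,1)$.

Let $U(t,\mu)$ be the unitary solution of $\partial_tU=\ii\mu YU$ with
$U(t_0,\mu)=1$, and put $U(\mu)=U(t_1,\mu)$. The multiplicity of $\mu$ as an
eigenvalue of the system equals that of $e^{\ii\theta}$ as an eigenvalue of
$U(\mu)$.

\medskip\noindent\emph{Step 3: averaging over $\theta$.}
From $\partial_t(U^*\partial_\mu U)=\ii U^*YU$ we get
\[
 -\ii U(\mu)^*U'(\mu)=\int_IU(t,\mu)^*Y(t)U(t,\mu)\dd t>0 .
\]
The family $U(\mu)$ is analytic and unitary for real $\mu$, so its eigenvalues
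can be written as $e^{\ii\theta_l(\mu)}$ with $\theta_l$ real analytic. The
last identity shows that $\theta_l'>0$ and $\sum_l\theta_l'=\int_I\tr Y\dd t$.
Averaging the count of Step~2 over $\theta$ gives
\[
 k\leq\frac1{2\pi}\sum_l\bigl(\theta_l(1)-\theta_l(-1)\bigr)
 =\frac1\pi\int_I\tr Y\dd t .
\]
Now let $\varepsilon\to0$ and use $\tr PXP\leq\tr X$.
\end{proof}

By \eqref{eq:moments}, the count will have P\'olya's constant if
$\tr X(t)\leq M_1|\Omega_t|$. The rest of the paper constructs such operators.

\section{The Operator Envelope on a Cross-Section}\label{sec:envelope}

Fix an integer $m\geq3$ and define, on $\R^d$,
\[
 c(\xi)=\max\{1,|\xi|\}^{2m-2},\qquad
 e(\xi)=\frac1m\bigl(|\xi|^{2m}-1\bigr)_+ .
\]
For all $\xi\in\R^d$ and $\tau\in\R$,
\begin{equation}\label{eq:symbol}
 \frac{(|\xi|^2+\tau^2)^m-1}{m}\geq c(\xi)\tau^2+e(\xi)-(1-|\xi|^2)_+ .
\end{equation}
This is the tangent line inequality for $r\mapsto r^m$, taken at $r=1$ if
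$|\xi|\leq1$ and at $r=|\xi|^2$ otherwise. For $|\xi|>1$ write $z=|\xi|^2-1$
and split $e=e_1+e_2$, where
\[
 e_1=\frac{(1+z)^{m-2}(1+2z)-1}{m},\qquad e_2=\frac{(1+z)^{m-2}z^2}{m}.
\]
Put $\beta=z^2/e_1$ for $|\xi|>1$, and $\beta=e_1=e_2=0$ for $|\xi|\leq1$. The
binomial theorem gives $e_1\geq z+\frac12(m-2)z^2$, and so
\begin{equation}\label{eq:beta}
 0\leq\beta(\xi)\leq\min\Bigl\{(|\xi|^2-1)_+,\frac2{m-2}\Bigr\}.
\end{equation}

Let $\Sigma\subset\R^d$ be bounded and open. An \emph{admissible cutoff} for
$\Sigma$ is a compactly supported measurable function $v:\R^d\to[0,1]$,
together with bounded operators $F_j:L^2(\Sigma)\to L^2(\R^d)$,
$j\in\{m-2,m-1\}$, such that
\begin{equation}\label{eq:admissible}
 \int_\Sigma(1-v)h\,\overline g\dd x=\ip{|D|^jh}{F_jg}
 \qquad\bigl(h\in C_c^\infty(\Sigma),\ g\in L^2(\Sigma)\bigr).
\end{equation}
Functions on $\R^d$ are restricted to $\Sigma$ before $F_j$ is applied.
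Condition \eqref{eq:admissible} expresses the part of $h$ removed by the cutoff
in terms of high derivatives of $h$.

For real $v\in L^1(\R^d)$, let $T_v$ be the self-adjoint operator on $\cH$ with
\[
 \ip{T_va}{a}=\int_{\R^d}v\Bigl(\re\bigl(E_{3/2}a\,\overline{E_{-1/2}a}\bigr)
 -|E_{1/2}a|^2\Bigr)\dd x .
\]
By \eqref{eq:hs} it is of trace class, and its trace is $(M_1-M_1)\int v=0$.
With the radial multipliers
\[
 \chi_1=\min\{|\xi|,|\xi|^{-1}\}^{m-1},\qquad
 \chi_2=|\xi|^{m-2}\kappa^{3/2}\ind_B,
\]
we define the \emph{commutator}, \emph{leakage} and \emph{remainder} costs of
an admissible cutoff by
\begin{align*}
 \cC&=\tfrac12\trn{T_v},\qquad\qquad
 \cL=\tfrac14\hs{\beta(D)^{1/2}vE_{-1/2}}^2,\\
 \cR&=2\trn{\chi_1(D)F_{m-1}E_{1/2}}+\hs{F_{m-1}E_{1/2}}^2\\
 &\quad+\trn{\chi_2(D)F_{m-2}E_{-1/2}}+\tfrac m4\hs{F_{m-2}E_{-1/2}}^2 .
\end{align*}
Finally, for $h\in L^2(\R^d)$ put $Jh=\kappa^{1/2}\wh h|_B\in\cH$.

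\begin{proposition}[Operator envelope]\label{prop:envelope}
For every admissible cutoff with $\cR<\infty$ there is an operator $X\geq0$ on
$\cH$ with
\begin{equation}\label{eq:trace}
 \tr X\leq M_1\int_{\R^d}v\dd x+\cC+\cL+\cR
\end{equation}
such that, for all $h\in C_c^\infty(\Sigma)$ and $b\in\cH$,
\begin{align}
 2\re\ip{Jh}{b}-\ip{Xb}{b}&\leq\int_{\R^d}c\,|\wh h|^2\dd\xi,\label{eq:kinetic}\\
 -\ip{XJh}{Jh}&\leq\int_{\R^d}\bigl(e-(1-|\xi|^2)_+\bigr)|\wh h|^2\dd\xi .
 \label{eq:potential}
\end{align}
\end{proposition}

\begin{proof}
Let $S=E_{1/2}^*vE_{1/2}$. Then $S\geq0$ and $\tr S=M_1\int v$.

\medskip\noindent\emph{Step 1: the kinetic term.}
Put $g=E_{1/2}b$. By \eqref{eq:admissible} with $j=m-1$,
\[
 \ip{Jh}{b}=\ip hg=\ip{c(D)^{1/2}h}{\tilde g},\qquad
 \tilde g=c(D)^{-1/2}(vg)+\min\{1,|D|\}^{m-1}F_{m-1}g .
\]
Hence $2\re\ip{Jh}{b}\leq\int c|\wh h|^2+\norm{\tilde g}^2$. Since $c\geq1$ and
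$v^2\leq v$,
\[
 \norm{\tilde g}^2\leq\ip{Sb}{b}+2\re\ip{vg}{\chi_1(D)F_{m-1}g}
 +\norm{F_{m-1}g}^2=:\ip{(S+R_1)b}{b}.
\]
Because $vE_{1/2}$ is a contraction, $\trn{R_1}$ is at most the sum of the
first two terms of $\cR$.

\medskip\noindent\emph{Step 2: the potential term.}
Put $a=Jh$, $f=E_{-1/2}a$ and $w=h-f$. Thus $\wh f=\ind_B\wh h$. The function
\[
 (1+\Delta)h=E_{3/2}a-(|D|^2-1)w
\]
belongs to $C_c^\infty(\Sigma)$. Pair it with $f$ and apply
\eqref{eq:admissible} with $j=m-2$:
\begin{align*}
 \int_B\kappa^2|\wh h|^2\dd\xi
 &=\re\ip{E_{3/2}a}{vf}+\re\ip{|D|^{m-2}E_{3/2}a}{F_{m-2}f}\\
 &\quad-\re\ip{(|D|^2-1)w}{vf}-\re\ip{|D|^{m-2}(|D|^2-1)w}{F_{m-2}f}.
\end{align*}
The first term on the right is $\ip{(S+T_v)a}{a}$. In the second, the Fourier
transform of $|D|^{m-2}E_{3/2}a$ is $\chi_2a$. By the Cauchy--Schwarz
inequality, the third and fourth terms are at most
\[
 \int e_1|\wh h|^2+\tfrac14\norm{\beta(D)^{1/2}(vf)}^2
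 \qquad\text{and}\qquad
 \int e_2|\wh h|^2+\tfrac m4\norm{F_{m-2}f}^2,
\]
respectively. Consequently,
\[
 \int_B\kappa^2|\wh h|^2\dd\xi-\int_{\R^d}e|\wh h|^2\dd\xi
 \leq\ip{(S+T_v+R_2)a}{a},
\]
where $R_2$ is self-adjoint and $\trn{R_2}$ is at most $\cL$ plus the last two
terms of $\cR$.

The operator $X=S+(T_v)_++|R_1|+|R_2|$ therefore satisfies \eqref{eq:kinetic}
and \eqref{eq:potential}. Since $\tr T_v=0$, we have $\tr(T_v)_+=\cC$, and
\eqref{eq:trace} follows.
\end{proof}

We next show that $\cC$ and $\cL$ are boundary terms. Suppose that
\begin{equation}\label{eq:split}
 v=v_0+v_1,\qquad v_0,v_1\in L^1(\R^d;\R)\cap L^\infty,\qquad \TV(v_1)<\infty,
\end{equation}
where $\TV(v_1)$ is the total mass of the measure $|\nabla v_1|$. The summand
$v_0$ allows for features, such as many small holes, whose perimeter is large
compared with their volume.

\begin{lemma}[Commutator cost]\label{lem:commutator}
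Assume \eqref{eq:split}. If $n\geq3$, then
\begin{equation}\label{eq:comm-high}
 \cC\leq M_1\Bigl(\frac{\norm{v_0}_{L^1}}{\sqrt3}
 +\frac{n}{2\sqrt{n-1}}\TV(v_1)\Bigr).
\end{equation}
If $n=2$ and $v_0=0$, then $\cC\leq0.785\,M_1\TV(v_1)$.
\end{lemma}

\begin{proof}
Multiplication by $(2\pi)^{d/2}\kappa^{1/2}$ is a unitary map from $\cH$ to
$L^2(B,\sigma)$. It turns $T_v$ into the operator with kernel
\begin{equation}\label{eq:kernel}
 \tfrac12(r-r')^2\int_{\R^d}v(x)e^{-\ii(\xi-\eta)\cdot x}\dd x,
 \qquad r=\kappa(\xi),\quad r'=\kappa(\eta).
\end{equation}
For fixed $x$, multiplying a kernel by $e^{-\ii(\xi-\eta)\cdot x}$ is a unitary
conjugation and preserves the trace norm. Let $\sigma_0$ be the image of
$\sigma$ under $\kappa$. It is a measure on $(0,1)$ with mass $nM_1$ and density
proportional to $(1-r^2)^{(n-3)/2}$.

\medskip\noindent\emph{Step 1: the part $v_0$.}
By \eqref{eq:kernel}, $\trn{T_{v_0}}\leq\norm{v_0}_{L^1}\trn A$, where $A$ has
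kernel $\frac12(r-r')^2$. This self-adjoint operator has trace zero and rank at
most three, so $\frac12\trn A=\norm A\leq\sqrt{2/3}\,\hs A$. Let $r,r'$ be
independent with law $\sigma_0/(nM_1)$. The moments of a coordinate on the
sphere satisfy $\E r^{l+2}=\frac{l+1}{n+l}\E r^l$, and the polar decomposition
of a Gaussian vector gives $(\E r)^2\geq2/(\pi n)$. Hence, for $n\geq3$,
\[
 n^2\,\E(r-r')^4\leq\frac{6n}{n+2}+6-\frac{32n}{\pi(n+1)}
 \leq1.815+\frac{8.38-1.81n}{(n+1)(n+2)}<2 .
\]
Thus $\hs A^2\leq M_1^2/2$, which gives the first term in \eqref{eq:comm-high}.

\medskip\noindent\emph{Step 2: the part $v_1$.}
Since $r'^2-r^2=(\xi+\eta)\cdot(\xi-\eta)$, we have
\[
 (r-r')^2=q(r,r')\,(\xi+\eta)\cdot(\xi-\eta),\qquad q(r,r')=\frac{r'-r}{r'+r}.
\]
Integrate by parts in \eqref{eq:kernel}. This writes $T_{v_1}$ as an integral,
with respect to $|\nabla v_1|$, of unitary conjugates of $Z_\nu+Z_\nu^*$. Here
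$\nu$ is a unit vector and $Z_\nu$ has kernel
$-\frac\ii2(\xi\cdot\nu)q(r,r')$. The image of $(\xi\cdot\nu)^2\sigma$ under
$\kappa$ is $\sigma_1=d^{-1}(1-r^2)\sigma_0$. Let
$Q:L^2(\sigma_0)\to L^2(\sigma_1)$ be the operator with kernel $q$. Then
$\trn{Z_\nu}=\frac12\trn Q$, and
\begin{equation}\label{eq:Q}
 \tfrac12\trn{T_{v_1}}\leq\tfrac12\trn Q\,\TV(v_1).
\end{equation}
To bound $\trn Q$ we use the fact that, for real $f$ and $g$ in one $L^2$
space, the kernel $f\otimes g-g\otimes f$ has trace norm
$2(\norm f^2\norm g^2-\ip fg^2)^{1/2}$.

\medskip\noindent\emph{Step 3: the case $n\geq3$.}
Write $q=\int_0^\infty(r'-r)e^{-\tau(r+r')}\dd\tau$ and put
$\mu_l(\tau)=\int r^le^{-2\tau r}\dd\sigma_0$. The density of
$e^{-2\tau r}\sigma_0$ is log-concave. The moments of any log-concave density on
the half-line satisfy $\mu_0\mu_2\leq2\mu_1^2$ \cite{KPB1961}. On
$L^2(\sigma_0)$ the kernel $q$ therefore has trace norm at most
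$\int_0^\infty2\mu_1\dd\tau=nM_1$. Since $\sigma_1\leq\sigma_0/d$, we get
$\trn Q\leq nM_1/\sqrt d$, and \eqref{eq:comm-high} follows.

\medskip\noindent\emph{Step 4: the case $n=2$.}
Now $M_1=1/4$. Substitute $r=(1-y^2)/(1+y^2)$ with $0<y<1$. Then
\[
 \mathrm d\sigma_0=\frac{2\dd y}{\pi(1+y^2)}\leq\frac2\pi\dd y,\qquad
 \mathrm d\sigma_1=\frac{8y^2\dd y}{\pi(1+y^2)^3}\leq\frac{32}{27\pi}\dd y,
\]
and $q=(y^2-y'^2)\sum_{l\geq0}(yy')^{2l}$. On $L^2((0,1),\mathrm dy)$ this
kernel has trace norm at most
\[
 \sum_{l\geq0}\frac{4}{(4l+3)\sqrt{(4l+1)(4l+5)}}
 \leq\frac4{3\sqrt5}+\sum_{l\geq1}\frac4{(4l+1)(4l+5)}
 =\frac4{3\sqrt5}+\frac15<\frac45 .
\]
Hence $\frac12\trn Q\leq\frac12\cdot\frac8{3\sqrt3\,\pi}\cdot\frac45<0.785\,M_1$,
and \eqref{eq:Q} completes the proof.
\end{proof}

Computing the Hilbert--Schmidt norm in Fourier space gives
\begin{equation}\label{eq:H}
 \cL=\frac14\int_{\R^d}H(p)|\wh v(p)|^2\dd p,\qquad
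 H(p)=\int_B\beta(\xi+p)\dd\sigma(\xi).
\end{equation}
We shall see that $H(p)=O(|p|^{3/2})$. Because $3/2>1$, the leakage is bounded
by a perimeter with no logarithmic factor. The heat flow argument below follows
Ledoux~\cite{Ledoux1994}.

\begin{lemma}[Leakage cost]\label{lem:leak}
Assume \eqref{eq:split} and $0\leq v\leq1$. If
$H(p)\leq A\min\{1,(\ell|p|)^{3/2}\}$ for constants $A,\ell>0$, then
\[
 \cL\leq A\bigl(0.57\,\norm{v_0}_{L^1}+0.337\,\ell\TV(v_1)\bigr).
\]
\end{lemma}

\begin{proof}
Since $0\leq v\leq1$, we have $|(1-e^{\tau\Delta})v|\leq1$ and
$|\nabla e^{\tau\Delta}v|\leq(4\pi\tau)^{-1/2}$. Hence
\begin{align}
 \ip{v}{(1-e^{\tau\Delta})v}
 &=\ip{v_0}{(1-e^{\tau\Delta})v}
 +\int_0^\tau\!\!\int_{\R^d}\nabla e^{\tau'\Delta}v\cdot\mathrm d(\nabla v_1)\dd\tau'\notag\\
 &\leq\norm{v_0}_{L^1}+\sqrt{\tau/\pi}\,\TV(v_1).\label{eq:heat}
\end{align}
From $\min\{1,z\}\leq3z/(z+2)$ we get $H(p)\leq3^{3/4}A\,\Psi(|p|^2)$, where
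$\Psi(z)=(z/(z+2\ell^{-2}))^{3/4}$. This is a composition of two Bernstein
functions, with $\Psi(0)=0$ and $\Psi(\infty)=1$. So
$\Psi(z)=\int_0^\infty(1-e^{-\tau z})\dd\mu(\tau)$ for a probability measure
$\mu$. Using $\int_0^\infty(1-e^{-\tau p^2})p^{-2}\dd p=\sqrt{\pi\tau}$, we find
\[
 \int_0^\infty\sqrt{\tau/\pi}\dd\mu(\tau)
 =\frac1\pi\int_0^\infty\frac{\Psi(p^2)}{p^2}\dd p
 =\frac{\Gamma(1/4)\Gamma(1/2)}{2\sqrt2\,\pi\,\Gamma(3/4)}\,\ell<0.591\,\ell .
\]
Integrate \eqref{eq:heat} against $\mu$, and use \eqref{eq:H} and
$3^{3/4}/4<0.57$.
\end{proof}

\section{Volume-Only Eigenvalue Bounds}\label{sec:main-results}

Combining the envelope with the counting principle reduces \eqref{eq:main} to
an inequality for a single cross-section.

\begin{proposition}[Reduction to cross-sections]\label{prop:reduction}
Let $m\geq3$ be an integer and let $\gamma>0$. Suppose that every nonempty
finite union $\Sigma$ of bounded open boxes in $\R^d$ has an admissible cutoff
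with
\begin{equation}\label{eq:section}
 M_1\int v\dd x+\cC+\cL+\cR\leq M_1\bigl(|\Sigma|-\gamma|\Sigma\setminus(\Sigma+y)|\bigr)
 \qquad(y\in\R^d,\ |y|\leq1).
\end{equation}
Then \eqref{eq:main} holds for all $s\geq m$, all $\Omega$ and all $k$, with
$\delta_n>0$ depending only on $n$ and $\gamma$.
\end{proposition}

\begin{proof}
By \eqref{eq:monotone} and scaling, it suffices to show that
$\lambda_k^{(m)}<1$ implies
\begin{equation}\label{eq:goal}
 C_n^{-n/2}V\geq k+\delta_nk^{1-1/n}.
\end{equation}
By \eqref{eq:minmax}, there are a $k$-dimensional space
$\cV\subset C_c^\infty(\Omega)$ and $\delta>0$ such that
$\norm{(-\Delta)^{m/2}u}^2\leq(1-m\delta)\norm u^2$ on $\cV$. Choose a finite
union $\Omega'\subset\Omega$ of bounded open coordinate boxes that contains the
supports of all these functions. Put $V'=|\Omega'|$.

\medskip\noindent\emph{Step 1: choice of the coordinate $t$.}
The function $\psi(y)=|\Omega'\setminus(\Omega'+y)|$ is subadditive on $\R^n$,
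and $\int_{\R^n}(V'-\psi)\dd y=V'^2$. Let $(2L)^n=2V'$. Then some
$y_0\in[-L,L]^n$ has $\psi(y_0)\geq V'/2$. Write $y_0$ as a sum of
$n\lceil L\rceil$ vectors of length at most one, each parallel to a coordinate
axis. One of them, $y$, satisfies
\begin{equation}\label{eq:shift}
 \psi(y)\geq\frac{V'}{2n(1+L)} .
\end{equation}
Relabel the coordinates so that $y$ is orthogonal to the $t$-axis.

\medskip\noindent\emph{Step 2: counting.}
The sections $\Omega'_t=\{x:(x,t)\in\Omega'\}$ are piecewise constant in $t$.
Let $X(t)$ be the operator given by Proposition~\ref{prop:envelope} for the
cutoff in \eqref{eq:section}, and let $X(t)=0$ if the section is empty. For
$u\in\cV$ put $a_u(t)=Ju(\cdot,t)$. Both $u(\cdot,t)$ and
$\partial_tu(\cdot,t)$ belong to $C_c^\infty(\Omega'_t)$. Apply
\eqref{eq:potential} to the first and \eqref{eq:kinetic} to the second, and
integrate over an interval containing the projection of $\Omega'$. By
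\eqref{eq:symbol} and Plancherel's theorem, the left side of
\eqref{eq:count-hyp} is at most
\[
 \frac1m\Bigl(\norm{(-\Delta)^{m/2}u}^2-\norm u^2\Bigr)\leq-\delta\norm u^2 .
\]
Lemma~\ref{lem:count}, together with \eqref{eq:trace}, \eqref{eq:section} and
\eqref{eq:moments}, now gives
\[
 k\leq\frac1\pi\int\tr X(t)\dd t\leq C_n^{-n/2}\bigl(V'-\gamma\psi(y)\bigr).
\]
In particular $V'\geq C_n^{n/2}k\geq C_n^{n/2}$. By \eqref{eq:shift}, $\psi(y)$
is then at least a dimensional constant times $V'^{\,1-1/n}$, and hence at least
a dimensional constant times $k^{1-1/n}$. Since $V'\leq V$, this proves
\eqref{eq:goal}.
\end{proof}

\subsection{Higher dimensions}

For $n\geq3$, the complement of a section can have fine structure of any
density. We therefore define the cutoff through a local average of the
complement.

\begin{theorem}[P\'olya's inequality in dimensions $n\geq3$]\label{thm:high}
Let $n\geq3$. There is $\delta_n>0$ such that, for every $s\geq15n$, every open
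set $\Omega\subset\R^n$ of finite positive measure $V$, and every $k\geq1$,
\[
 \lambda_k^{(s)}\geq C_n^sV^{-2s/n}\bigl(k+\delta_nk^{1-1/n}\bigr)^{2s/n}.
\]
\end{theorem}

\begin{proof}
We verify \eqref{eq:section} with $m=15n$.

\medskip\noindent\emph{Step 1: the cutoff.}
Let $\varphi$ be the probability density on $\R^d$ proportional to $e^{-6|y|}$.
Put $K=\R^d\setminus\Sigma$ and
\[
 \rho=\varphi*\ind_K,\qquad \Lambda=e^{36\sqrt n},\qquad
 v=(1-\Lambda\rho)_+,\qquad \vartheta=1-v-\rho,\qquad G=\int_{\R^d}\vartheta\dd x .
\]
Then $0<\rho<1$, the function $v$ has compact support, and
$\vartheta\geq\rho(1-\rho)$. Since $\int(1-\rho)=|\Sigma|$,
\begin{equation}\label{eq:gain}
 \int v\dd x=|\Sigma|-G .
\end{equation}
Thus $G$ is the volume saved. In \eqref{eq:split} take
\[
 v_1=\min\Bigl\{1,\frac{\log(1/\rho)}{\log\Lambda}\Bigr\},\qquad v_0=v-v_1 .
\]
Where $\rho\leq1/\Lambda$ we have $|v_0|=\Lambda\rho=\vartheta/(1-\Lambda^{-1})$.
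Elsewhere $\vartheta=1-\rho$, and convexity of $-\log$ gives
$|v_0|\leq\vartheta/(1-\Lambda^{-1})$. Moreover $|\nabla\varphi|=6\varphi$
almost everywhere, so
$|\nabla\rho|\leq6\min\{\rho,1-\rho\}\leq12\rho(1-\rho)$. Therefore
$|\nabla v_1|\leq12\vartheta/\log\Lambda$ almost everywhere, and
\begin{equation}\label{eq:v0v1}
 \norm{v_0}_{L^1}\leq1.001\,G,\qquad \TV(v_1)\leq\frac{G}{3\sqrt n}.
\end{equation}
Lemma~\ref{lem:commutator} and $n/(n-1)\leq3/2$ give
\begin{equation}\label{eq:C-high}
 \cC\leq(0.578+0.205)M_1G=0.783\,M_1G .
\end{equation}

\medskip\noindent\emph{Step 2: the leakage.}
By \eqref{eq:beta}, $H\leq2nM_1/(15n-2)\leq M_1/7$. Under $\sigma/(nM_1)$, the
variable $r=\kappa(\xi)$ is independent of the uniform direction
$\theta=\xi/|\xi|$. Its density is at most
\[
 \frac{2\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)}\leq\sqrt{2n/\pi}.
\]
We have $|\xi+p|^2-1\leq Z-r^2$, where $Z=2(p\cdot\theta)_++|p|^2$. Also
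$(\E Z^2)^{1/2}\leq\sqrt{2/d}\,|p|+|p|^2$ and $2/d\leq3/n$. Put $z=\sqrt n|p|$.
Integrating first in $r$, we obtain from \eqref{eq:beta} that
\[
 H(p)\leq nM_1\sqrt{2n/\pi}\cdot\tfrac23\,\E Z^{3/2}
 \leq0.532\,M_1(\sqrt3\,z+z^2)^{3/2}.
\]
For $z\leq1/5$ this is at most $1.43M_1z^{3/2}\leq\frac17M_1(5z)^{3/2}$. So
Lemma~\ref{lem:leak} applies with $A=M_1/7$ and $\ell=5\sqrt n$. With
\eqref{eq:v0v1} it yields
\begin{equation}\label{eq:L-high}
 \cL\leq\tfrac17(0.571+0.562)M_1G\leq0.162\,M_1G .
\end{equation}

\medskip\noindent\emph{Step 3: translates of the section.}
The characteristic function of $\varphi$ is $\Phi(p)=(1+|p|^2/36)^{-n/2}$. Since
$0<\Phi\leq1$,
\begin{equation}\label{eq:boundary}
 \int_\Sigma\rho\dd x=\int(1-\Phi)|\wh{\ind_\Sigma}|^2\dd p
 \leq\int(1-\Phi^2)|\wh{\ind_\Sigma}|^2\dd p=\int\rho(1-\rho)\dd x\leq G .
\end{equation}
In particular $\int_\Sigma(1-v)=\int_\Sigma(\vartheta+\rho)\leq2G$. With
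$\zeta=n|p|^2/72$ we have $1-\Phi\geq\zeta/(1+\zeta)$, and hence
\[
 \min\{2,N\zeta\}\leq(2+N)(1-\Phi(p))\qquad(N>0).
\]
We combine this with \eqref{eq:boundary} and the identity
$|\Sigma\setminus(\Sigma+y)|=\int(1-\cos p\cdot y)|\wh{\ind_\Sigma}|^2\dd p$.
For $|y|\leq1$ we have $1-\cos p\cdot y\leq\min\{2,12\zeta\}$, so
\begin{equation}\label{eq:unit-shift}
 |\Sigma\setminus(\Sigma+y)|\leq14\,G\qquad(|y|\leq1).
\end{equation}
Next let $j\in\{m-2,m-1\}$, and write
\[
 A_j=\int|y|^{2j}\varphi(y)\dd y=36^{-j}\,d(d+1)\cdots(d+2j-1).
\]
Then
\[
 \int|y|^{2j}(1-\cos p\cdot y)\varphi(y)\dd y
 \leq\min\Bigl\{2A_j,\frac{|p|^2A_{j+1}}{2d}\Bigr\}=A_j\min\{2,N\zeta\},
\]
where $N=(d+2j)(d+2j+1)/(d(d+1))\leq45^2$. Consequently,
\begin{equation}\label{eq:weighted-shift}
 \int|y|^{2j}\,|\Sigma\setminus(\Sigma+y)|\,\varphi(y)\dd y\leq2027\,A_jG .
\end{equation}

\medskip\noindent\emph{Step 4: the Taylor remainder.}
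For a unit vector $\theta$ put
\[
 \varepsilon_j=\frac1{(j!)^2}\int|y\cdot\theta|^{2j}\varphi(y)\dd y
 =36^{-j}\,\frac{(2j-1)!!}{j!}\cdot\frac{n(n+2)\cdots(n+2j-2)}{j!}.
\]
The middle factor is at most $2^j$. The last factor is $2^j$ times the $j$th
Taylor coefficient of $(1-z)^{-n/2}$. Evaluating that series at $z=8/9$ bounds
the coefficient by $(9/8)^j3^n$. Thus $\varepsilon_j\leq8^{-j}3^n$. As
$j\geq15n-2$ and $36\sqrt n\leq20.79\,n$, it follows that
\begin{equation}\label{eq:eps}
 \Lambda\varepsilon_j\leq e^{-7.9n}.
\end{equation}

On $\R^d\times\R^d$ consider the measure
$\mathrm d\nu=\ind_\Sigma(x)\ind_K(x-y)\varphi(y)\dd x\dd y$. Define
$U:L^2(\R^d)\to L^2(\nu)$ and $W:L^2(\Sigma)\to L^2(\nu)$ by
\[
 (Uf)(x,y)=\bigl(t_y(D)f\bigr)(x),\qquad
 (Wg)(x,y)=\frac{1-v(x)}{\rho(x)}\,g(x),
\]
where
\[
 t_y(\xi)=|\xi|^{-j}\Bigl(1-e^{-\ii y\cdot\xi}\sum_{l<j}\frac{(\ii y\cdot\xi)^l}{l!}\Bigr),
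 \qquad |t_y(\xi)|\leq\frac{|y\cdot\xi|^j}{j!\,|\xi|^j}.
\]
For $h\in C_c^\infty(\Sigma)$, the value $(U|D|^jh)(x,y)$ is $h(x)$ minus the
Taylor polynomial of $h$ centered at $x-y$. That polynomial vanishes when
$x-y\in K$. So $U|D|^jh=h(x)$ holds $\nu$-almost everywhere, and integration in
$y$ shows that $F_j=U^*W$ satisfies \eqref{eq:admissible}.

Plancherel's theorem gives $\norm U^2\leq\varepsilon_j$. Since
$1-v\leq\Lambda\rho$, we have
$\norm{Wg}^2\leq\Lambda\int_\Sigma(1-v)|g|^2$. Hence, by \eqref{eq:hs} and
Step~3,
\[
 \hs{WE_{\pm1/2}}^2\leq2\Lambda G\,nM_1 .
\]
Let $\chi$ be $\chi_1$ or $\chi_2$. It is radial, and
$(2\pi)^{-d}\int\chi^2\leq M_0\leq nM_1$; for $\chi_1$ this uses $2m-2\geq3d$.
The mean of $|t_y|^2$ over any sphere centered at the origin is at most
$\varepsilon_j|y|^{2j}/A_j$. So \eqref{eq:weighted-shift} gives
\[
 \hs{U\chi(D)}^2=\int(2\pi)^{-d}\int|t_y(\xi)|^2\chi(\xi)^2\dd\xi\dd\nu
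 \leq2027\,\varepsilon_jG\,nM_1 .
\]
The trace norm of a product is at most the product of the Hilbert--Schmidt
norms. Therefore
\[
 \trn{\chi(D)F_jE_{\pm1/2}}\leq65\,n\sqrt{\Lambda\varepsilon_j}\,M_1G,\qquad
 \hs{F_jE_{\pm1/2}}^2\leq2n\Lambda\varepsilon_jM_1G .
\]
By \eqref{eq:eps} and $n\geq3$,
\begin{equation}\label{eq:R-high}
 \cR\leq n\bigl(195e^{-3.95n}+(2+7.5n)e^{-7.9n}\bigr)M_1G\leq0.005\,M_1G .
\end{equation}

Adding \eqref{eq:C-high}, \eqref{eq:L-high} and \eqref{eq:R-high} gives
$\cC+\cL+\cR\leq0.95\,M_1G$. By \eqref{eq:gain} and \eqref{eq:unit-shift},
inequality \eqref{eq:section} holds with $\gamma=1/280$.
Proposition~\ref{prop:reduction} completes the proof.
\end{proof}

\subsection{The two-dimensional case}

In the plane the sections are unions of intervals. We can then remove a collar
of fixed width and expand about the nearest endpoint, which leads to a much
lower threshold.

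\begin{theorem}[P\'olya's inequality in dimension two]\label{thm:plane}
There is $\delta_2>0$ such that, for every $s\geq5$, every open set
$\Omega\subset\R^2$ of finite positive measure $V$, and every $k\geq1$,
\[
 \lambda_k^{(s)}\geq\Bigl(\frac{4\pi(k+\delta_2\sqrt k\,)}{V}\Bigr)^s .
\]
\end{theorem}

\begin{proof}
We verify \eqref{eq:section} with $m=5$. Here $d=1$, $M_1=1/4$ and
$M_{-1}=1/2$.

\medskip\noindent\emph{Step 1: the cutoff.}
Put
\[
 R=\tfrac32,\qquad \Gamma=\{x\in\Sigma:\dist(x,\R\setminus\Sigma)\leq R\},
 \qquad v=\ind_{\Sigma\setminus\Gamma},\qquad G=|\Gamma| .
\]
A component of $\Sigma$ longer than $2R$ contributes two jumps to $v$ and length
$2R$ to $\Gamma$. The other components contribute no jumps. Hence
$\TV(v)\leq G/R$, and Lemma~\ref{lem:commutator} gives
\begin{equation}\label{eq:C-plane}
 \cC\leq0.524\,M_1G .
\end{equation}

\medskip\noindent\emph{Step 2: the leakage.}
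For $z=\xi^2-1>0$,
\[
 \beta(\xi)=\frac{5z}{5+9z+7z^2+2z^3}
 \leq\min\Bigl\{\frac5{9+2\sqrt{35}},\frac z{1+z}\Bigr\}
 \leq\min\Bigl\{\frac14,\,2(|\xi|-1)\Bigr\}.
\]
Thus $H\leq1/8$. For $|p|\leq1/2$ we also have
\[
 H(p)\leq\frac1{2\pi}\int_0^{|p|}\frac{2(|p|-y)}{\sqrt{y(2-y)}}\dd y
 \leq\frac{4|p|^{3/2}}{3\pi\sqrt{3/2}}\leq\frac18(2|p|)^{3/2}.
\]
Lemma~\ref{lem:leak}, with $A=M_1/2$, $\ell=2$ and $v_0=0$, yields
\begin{equation}\label{eq:L-plane}
 \cL\leq0.225\,M_1G .
\end{equation}

\medskip\noindent\emph{Step 3: the Taylor remainder.}
For $x\in\Gamma$, let $x_*$ be the nearest point of $\R\setminus\Sigma$. It is
unique except at finitely many $x$. For $h\in C_c^\infty(\Sigma)$ and
$j\in\{3,4\}$,
\[
 h(x)=\int_{x_*}^x\frac{(x-y)^{j-1}}{(j-1)!}\,h^{(j)}(y)\dd y
 =:\int_\R I_j(x,y)h^{(j)}(y)\dd y .
\]
Set $I_j(x,y)=0$ for $x\notin\Gamma$. Then \eqref{eq:admissible} holds with
$F_j=(-\ii\sgn D)^jI_j^*$, and the first factor is unitary. Up to finitely many
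points, $\Gamma$ is a disjoint union of intervals of length at most $R$, on each
of which $x_*$ is a fixed endpoint. Integrating over these intervals gives
\[
 \iint|I_j|\dd x\dd y\leq\frac{R^jG}{(j+1)!},\qquad
 \int\Bigl(\int|I_j|\dd x\Bigr)^2\dd y\leq\frac{R^{2j}G}{(2j+1)(j!)^2}.
\]
The operator $\chi(D)I_j^*E_\alpha$ is the integral against $I_j(x,y)$ of the
rank-one maps $a\mapsto(E_\alpha a)(x)\,\chi(D)\delta_y$. The functional
$a\mapsto(I_j^*E_\alpha a)(y)$ has norm at most
$M_{2\alpha}^{1/2}\int|I_j(x,y)|\dd x$. Therefore
\[
 \trn{\chi(D)F_jE_\alpha}\leq\frac{R^jG}{(j+1)!}
 \Bigl(\frac{M_{2\alpha}}{2\pi}\int\chi^2\Bigr)^{1/2},\qquad
 \hs{F_jE_\alpha}^2\leq\frac{M_{2\alpha}R^{2j}G}{(2j+1)(j!)^2}.
\]
We have $(2\pi)^{-1}\int\chi_1^2=16/(63\pi)$ and
$(2\pi)^{-1}\int\chi_2^2=3/512$. It follows that
\begin{align}
 \frac{\cR}{M_1G}
 &\leq\frac{R^4}{15}\sqrt{\frac4{63\pi}}+\frac{R^8}{5184}
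 +\frac{R^3}{6}\sqrt{\frac3{1024}}+\frac{5R^6}{504}\notag\\
 &\leq0.0480+0.0050+0.0305+0.1131<0.197.\label{eq:R-plane}
\end{align}

By \eqref{eq:C-plane}--\eqref{eq:R-plane}, $\cC+\cL+\cR\leq0.95\,M_1G$. Also
$\int v=|\Sigma|-G$, and $\Sigma\setminus(\Sigma+y)\subset\Gamma$ for
$|y|\leq1$. So \eqref{eq:section} holds with $\gamma=1/20$, and
Proposition~\ref{prop:reduction} applies with $C_2=4\pi$.
\end{proof}

\subsection{Numerical comparison of the constants}

Table~\ref{tab:constants} collects the bounds for the three costs, in units of
the saving $M_1G$. The argument works because their sum is less than one. The
last two columns compare the coefficient in \eqref{eq:li-yau} at the threshold
order with the coefficient proved here. The former tends to zero as
$s\to\infty$.

\begin{table}[ht]
\centering
\caption{Boundary costs and leading coefficients at the order $s=m_n$.}
\label{tab:constants}
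\medskip
\begin{tabular}{@{}cccccccc@{}}
\toprule
$n$ & $m_n$ & $\cC$ & $\cL$ & $\cR$ & Total & $n/(n+2m_n)$ & Present coefficient\\
\midrule
$2$ & $5$ & $0.524$ & $0.225$ & $0.197$ & $0.946$ & $1/6$ & $1$\\
$\geq3$ & $15n$ & $0.783$ & $0.162$ & $0.005$ & $0.950$ & $1/31$ & $1$\\
\bottomrule
\end{tabular}
\end{table}

\begin{remark}[Buckling problems]
For $0\leq r<s$, let $\lambda_k^{(s,r)}$ be the min--max values of
$\norm{(-\Delta)^{s/2}u}^2/\norm{(-\Delta)^{r/2}u}^2$ on $C_c^\infty(\Omega)$.
H\"older's inequality gives
$\lambda_k^{(s,r)}\geq(\lambda_k^{(s)})^{1-r/s}$. Theorems~\ref{thm:high} and
\ref{thm:plane} therefore give P\'olya's inequality
$\lambda_k^{(s,r)}>C_n^{s-r}(k/V)^{2(s-r)/n}$ for all these problems when
$s\geq m_n$.
\end{remark}

\section{Conclusions and Further Directions}\label{sec:conclusions}

We have shown that, for $s\geq5$ in the plane and for $s\geq15n$ in dimension
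$n\geq3$, every Dirichlet eigenvalue of $(-\Delta)^s$ on every open set of
finite measure exceeds its Weyl term. The excess is at least a multiple of
$k^{1-1/n}$ in the index, uniformly in the set. The counting principle supplies
the exact volume term, and the high-order vanishing at the boundary pays for all
the errors.

The theorems also locate the original conjecture on a scale of orders. Let
$s_n^*$ be the infimum of those $s>0$ for which \eqref{eq:polya} holds on every
open subset of $\R^n$ of finite measure. By \eqref{eq:monotone}, the inequality
holds for all $s>s_n^*$. By \eqref{eq:minmax}, $\lambda_k^{(s)}$ is upper
semicontinuous in $s$. P\'olya's Dirichlet conjecture is therefore equivalent to
$s_n^*\leq1$. We have proved that $s_n^*$ is finite in every dimension, and
together with \cite{KLS2019} our results give
\[
 0.492\leq s_2^*\leq5,\qquad s_n^*\leq15n\quad(n\geq3).
\]

The thresholds have not been optimized, and better cutoffs should lower them.
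The present argument cannot, however, reach $s\leq2$. The proof of
\eqref{eq:potential} applies Taylor's formula to $(1+\Delta)h$, which uses up
two derivatives before any volume is saved. Inequality \eqref{eq:symbol} also
discards all higher derivatives in $t$, and retaining them is a natural next
step toward the clamped plate. For the Laplacian there are no higher
derivatives to use, so the saving would have to come from another source, such
as the slope of the boundary relative to the sections. The corresponding upper
bounds for free boundary conditions are a further open question.

\end{document}
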